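\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Growth in $\SL_n(q)$, uniformly in the rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime power $q$ and let $G=\SL_n(q)$. We prove a product theorem for $G$ whose constants do not depend on $n$. A subset of $G$ grows by a factor $|G|^{\eps}$ on tripling, or has size at least $|G|^{1-\delta}$, or has an abnormally small orbit in an action on subspaces, field structures or forms. Consequences include a rank-independent form of the Bourgain--Gamburd flattening lemma, and a version of the `Gowers trick' in which high density is replaced by non-concentration on these subgroups. We also show that Cayley graphs of $G$ are expanders if and only if the corresponding Schreier graphs on $\delta n$-tuples of vectors are.
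\end{abstract}

\maketitle

Gowers \cite{gowers} showed that very dense subsets of a quasirandom group multiply to give the whole group. Gill \cite{gill} extended this to group actions, with a view to expanders and to the diameter and width of simple groups of unbounded rank. These methods supply the last stage of a growth argument, when the sets are already almost as large as the group. In bounded rank the earlier stages are supplied by the following theorem, due to Helfgott \cite{helfgott} for $\SL_2(p)$, and to Breuillard--Green--Tao \cite{bgt} and Pyber--Szab\'o \cite{ps} in general.

\begin{thm}\label{t: classical}
For every $n\geq2$ there is $\eps_n>0$ such that every generating set $A$ of $\SL_n(q)$ satisfies $A^3=\SL_n(q)$ or $|A^3|\geq|A|^{1+\eps_n}$.
\end{thm}

It is well known that $\eps_n$ must tend to $0$. For instance, adjoin a signed cyclic permutation matrix to $\SL_{n/2}(q)$. The result is a generating set $A$ of size about $|\SL_n(q)|^{1/4}$ with $|A^3|\leq q^{O(n)}|A|$. This set lies in two cosets of a subgroup of large index, so in unbounded rank the hypothesis of generation has to be made quantitative.

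We show that, over a fixed field, nothing else goes wrong. A set of intermediate size that does not grow by a fixed power of $|G|$ lies in few cosets of a subgroup from a short and familiar list.

\section{Main results}

Throughout, $q=p^f$ is a fixed prime power, $V=\F_q^n$ and $G=\SL_n(q)$. Call a subgroup of $\GL(V)$ \emph{geometric} if it is
\begin{itemize}
\item the stabilizer of an $\F_p$-subspace of $V$, or
\item the group $\{g\mid g\omega=\omega g\}$ for an $\F_p$-linear map $\omega:V_1\to V_2$, where $V_1,V_2\in\{V,V^*\}$.
\end{itemize}
The geometric subgroups of $G$ are the intersections of these with $G$. They include the maximal parabolic, subfield, extension-field, symplectic, orthogonal and unitary subgroups.

\begin{thm}\label{t: product}
For every $q$ and $\delta>0$ there are $\eps>0$ and $n_0$ such that, if $n\geq n_0$, every non-empty $A\subseteq G$ satisfies one of the following:
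\begin{enumerate}
\item $|A^3|\geq|G|^{\eps}|A|$;
\item $|A|\geq|G|^{1-\delta}$;
\item there is a geometric subgroup $H$ with $|G:H|\geq|G|^{\eps}$ such that $A$ lies in at most $|G:H|^{\delta}$ left cosets of $H$.
\end{enumerate}
\end{thm}

The point is that $\eps$ is independent of $n$. The corresponding convolution bound is as follows, where $\|\mu\|^2=\sum_g\mu(g)^2$.

\begin{thm}\label{t: flat}
For every $q$ and $\delta>0$ there are $\eps>0$ and $n_0$ with the following property. Let $n\geq n_0$ and let $\mu$ be a symmetric probability distribution on $G$ with $\|\mu\|^2\geq|G|^{\delta-1}$. Suppose that $\mu(xH)\leq|G:H|^{-\delta}$ for all $x\in G$ and all geometric $H$ of index at least $|G|^\eps$. Then $\|\mu*\mu\|\leq|G|^{-\eps}\|\mu\|$.
\end{thm}

\subsection{Consequences for diameter}

Write $\bar A=A\cup A^{-1}\cup\{1\}$. Gill \cite{gill} proved that a subset of $\SL_n(2)$ of density at least about $4^{-(1-\alpha)n}$ which meets a class of Singer type covers the group in $O_\alpha(1)$ steps. The next result applies to suitably spread sets of size $|G|^\delta$, however small $\delta$ is.

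\begin{thm}\label{t: cover}
For every $q$ and $\delta>0$ there are $k$ and $n_0$ with the following property. If $n\geq n_0$ and $\emptyset\neq A\subseteq G$ satisfies $|A\cap xH|\leq|G:H|^{-\delta}|A|$ for all $x\in G$ and all geometric $H$, then $\bar A^{\,k}=G$.
\end{thm}

\subsection{Consequences for expanders}

For a transitive $G$-set $\Omega$, let $\lambda_\Omega(\mu)$ be the norm of convolution by $\mu$ on the functions on $\Omega$ that sum to $0$. Always $\lambda_\Omega(\mu)\leq\lambda_G(\mu)$. We obtain a converse for a single action of degree about $|G|^\delta$.

\begin{thm}\label{t: expand}
For every $q$ and $0<\delta\leq\frac12$ there are $c>0$ and $n_0$ with the following property. Let $n\geq n_0$ and let $\Omega$ be the set of linearly independent $\lceil\delta n\rceil$-tuples in $V$. Then every symmetric probability distribution $\mu$ on $G$ satisfies
\[
\lambda_G(\mu)\leq\max\{\lambda_\Omega(\mu),|G|^{-1}\}^{c}.
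\]
\end{thm}

Taking $\mu$ to be a lazy random walk, we see that the spectral gap of any Cayley graph of $G$ is within a constant factor of that of its Schreier graph on $\Omega$.

\subsection{Earlier work}

The closest result known to us is the polynomial Bogolyubov theorem of Evra, Kindler and Lifshitz \cite{ekl}. It is uniform in $n$ and $q$, and is informative for sets of size at least $|G|^{1-c}$, with $c$ a small constant. We use it only in the proof of Theorem~\ref{t: cover}. The growth theorems of \cite{glps,lifshitz}, which settled the Product Decomposition Conjecture, are uniform in the rank, but they concern products of \emph{conjugates} of $A$. The recent structure theorem for $K$-approximate subgroups of arbitrary groups \cite{quant} has quasipolynomial bounds in $K$, so it gives no information when $K=|G|^\eps$.

Several of our devices are borrowed. Non-concentration hypotheses go back to Bourgain and Gamburd \cite{bg}; see also \cite{varju}. The limiting language of \S\ref{s: coarse} is that of Hrushovski's coarse dimension \cite{hrushovski}. Lemma~\ref{l: semistable} is the Harder--Narasimhan argument, Lemma~\ref{l: container} is modelled on the Katz--Tao lemma of sum-product theory, and Lemma~\ref{l: amplify} is dependent random choice. In \S\ref{s: sums} we use a linear form of Kemperman's transform. In \S\ref{s: limit} we obtain a large centralizer from a small conjugacy class, as in \cite{helfgott}, and compare setwise with pointwise stabilizers, as in \cite{hs}.

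\subsection{Structure of the paper}

In \S\ref{s: coarse} we state a limiting form of Theorem~\ref{t: product}, and \S\ref{s: actions} contains tools for linear actions. Consider a set that neither grows nor concentrates on geometric subgroups. In \S\ref{s: sums} we show that it avoids affine spaces of matrices. In \S\ref{s: tuples} we deduce that its orbits on random tuples have the expected size, to second order. In \S\ref{s: limit} this produces many elements of small rank, which forces the set to be large. Theorems~\ref{t: product}--\ref{t: expand} are deduced in \S\ref{s: deductions}.

\section{Coarse groups}\label{s: coarse}

\subsection{Quoted results}

We use the standard facts of additive combinatorics in \cite{tv}, including the Balog--Szemer\'edi--Gowers theorem, and the following three results. Here $C$ depends at most on $p$.

\begin{enumerate}
\item[(PFR)] \cite{ggmt} If $X\subseteq\F_p^N$ and $|X+X|\leq K|X|$, then $X$ is covered by $(2K)^C$ cosets of a subspace of size at most $|X|$.
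\item[(SR)] \cite{akz,lampert} Suppose a bilinear map $\beta$ of $\F_p$-spaces vanishes on a proportion $p^{-a}$ of pairs. Then there are subspaces $R_1,R_2$ of codimension at most $C(a+1)$ such that $\beta(R_1,R_2)$ spans a space of dimension at most $C(a+1)$. (That is, slice rank is linearly bounded by analytic rank.)
\item[(BG)] \cite[\S1.4]{tao} Suppose $\mu$ is a symmetric probability distribution on a finite group and $\|\mu*\mu\|\geq\|\mu\|/K$, with $K\geq2$. Then there are a $K^C$-approximate subgroup $A$ and an element $x$ with $|A|\leq K^C\|\mu\|^{-2}$ and $\mu(xA)\geq K^{-C}$.
\end{enumerate}

\subsection{Limits}

Logarithms are to base $q$, and we omit integer parts. Until \S\ref{s: deductions}, all objects are sequences along which $n\to\infty$, and limits are taken along a fixed non-principal ultrafilter. For a set $X$ and a subspace $S$ put
\[
e(X)=\lim n^{-2}\log|X|,\qquad d(S)=\lim n^{-1}\log|S|.
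\]
We call $e(X)$ the \emph{exponent} of $X$, and use the same word for positive numbers such as probabilities. A set is \emph{negligible} if its exponent is $0$, and $X\subseteq Y$ is \emph{full} if $e(X)=e(Y)$. A set of linear maps of rank $o(n)$ between spaces of dimension $O(n)$ is negligible. So is a set of subspaces that differ from a given one by $o(n)$ dimensions. When a quantity such as $d$ appears in a condition defining a set, we mean its value before taking the limit.

Two principles will be used freely. First, a limiting inequality that holds for all sequences drawn from given sets holds uniformly on those sets up to $o(1)$, as one sees by making the worst choice at each index. Second, by \emph{diagonalization}, limiting inequalities that can be met with arbitrarily small errors can be met exactly. In particular, infima over sequences are attained.

A property of a random object is \emph{typical} if it holds for all sequences of outcomes drawn from some events of probability tending to $1$. Countably many typical properties hold simultaneously. A typical property of an independent pair is typical in the second variable, for typical values of the first.

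\subsection{Orbits}

A \emph{coarse group} is a set $B\subseteq\GL(V)$ with $1\in B=B^{-1}$ and $e(B^3)=e(B)$. By Ruzsa's inequality, $e(B^k)=e(B)$ for every fixed $k$. For a subgroup $H$ put $c_B(H)=e(BH/H)$.

\begin{lem}\label{l: orbits}
Let $H,H'$ be subgroups and let $k\geq2$.
\begin{enumerate}
\item $e(B^k\cap H)=e(B)-c_B(H)$ and $e(B^kH/H)=c_B(H)$. Hence $B^2\cap H$ is a coarse group, $c_{B^2\cap H}(H')=c_B(H\cap H')-c_B(H)$, and $c_B(gHg^{-1})=c_B(H)$ for $g\in B^k$.
\item If a full subset of $B^k$ meets negligibly many left cosets of $H$, then $c_B(H)=0$.
\item $c_B(H\cap H')+c_B(\langle H,H'\rangle)\leq c_B(H)+c_B(H')$.
\end{enumerate}
\end{lem}

\begin{proof}
For $X\subseteq B^k$ we have $|X|\leq|XH/H|\,|X^{-1}X\cap H|$, and also $|B^kH/H|\,|B^k\cap H|\leq|B^{2k}|$. These give (1) and (2). For (3), note that
\[
|B^2\cap H|\,|B^2\cap H'|\leq|B^4\cap\langle H,H'\rangle|\,|B^4\cap H\cap H'|.\qedhere
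\]
\end{proof}

Suppose $B$ lies in a group that acts linearly on a space $U$ of dimension $O(n)$ over a fixed finite field $K\supseteq\F_p$. A subspace is \emph{invariant} if its stabilizer $H$ has $c_B(H)=0$. By (3), sums and intersections of invariant subspaces are invariant. We call $U$ \emph{irreducible} over $K$ if $d(U)>0$ and every invariant $K$-subspace $I$ has $d(I)\in\{0,d(U)\}$.

Let $Z$ be a subspace and let $w$ be uniformly random in $Z^{hn}$. Changing one entry of $w$ changes $\log|Bw|$ by $O(n)$, so its variance is $O(n^3)$ by the Efron--Stein inequality. Thus $e(Bw)$ has a typical value $F(h)$. The function $F$ is Lipschitz, $F(0)=0$, and $F$ is concave by (3). We define the \emph{slope}
\[
\sigma_B(Z)=\lim_{h\to0}F(h)/h.
\]

\subsection{The limiting theorem}

Put $W=V\oplus V^*$. This is a module for $\Lambda=\F_q\times\F_q$, and we call its $\Lambda$-submodules \emph{split} subspaces. For a tuple $w$ in $W$, let $S(w)$ be its $\Lambda$-span. Thus $d(S(w))\leq2x$ if $w\in W^{xn}$.

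\begin{lem}\label{l: geometric}
A geometric subgroup $H$ has $e(H)<1$ if and only if it is defined by a subspace $Z$ with $0<d(Z)<1$, or by a map $\omega$ that is not within rank $o(n)$ of a scalar in $\F_q$ (of $0$, if $V_1\neq V_2$). In that case, for every small $x>0$ there is $w\in W^{2xn}$ with $e(Hw)<e(Gw)$.
\end{lem}

\begin{proof}
In the excluded cases the orbit of $Z$ or $\omega$ is negligible, so $e(H)=1$. In the other cases it suffices to find $w$. For a subspace, take $xn$ vectors of $Z$ that are independent over $\F_q$, and pad with zeros. Then $e(Hw)\leq x\,d(Z)<x=e(Gw)$.

For a map, greedily choose $v_1,v_2,\dots\in V_1$ with all the $v_i,\omega v_i$ independent over $\F_q$. Suppose the process stops at a span $S$ with $d(S)=0$. Then $\omega v\in\lambda(v)v+S$ for all $v\in V_1\setminus S$. By additivity $\lambda$ is constant, so $\omega-\lambda$ has image in $S$, a contradiction. We can therefore take $w=(v_i,\omega v_i)_{i\leq xn}$, and then $e(Hw)\leq x<2x-x^2\leq e(Gw)$.
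\end{proof}

\begin{thm}\label{t: limit}
Let $A$ be a coarse group such that $c_A(H)>0$ for every geometric $H$ with $e(H)<1$. Then $e(A)=1$.
\end{thm}

From here to the end of \S\ref{s: limit}, $A$ satisfies this hypothesis and $\alpha=e(A)$. Then $\alpha>0$, and $V$ and $V^*$ are irreducible for $A$ over $\F_p$. For a split subspace $S$, write $\phi(S)=c_A(H)$, where $H$ is the pointwise stabilizer of $S$. By Lemma~\ref{l: orbits}, $\phi$ is monotone, $\phi(S)\leq d(S)$, $\phi(gS)=\phi(S)$ for $g\in A^k$, and
\begin{equation}\label{e: submod}
\phi(S+T)+\phi(S\cap T)\leq\phi(S)+\phi(T).
\end{equation}

\begin{lem}\label{l: semistable}
Every split subspace $S$ satisfies $\phi(S)\geq\frac\alpha2d(S)$.
\end{lem}

\begin{proof}
It suffices to prove $\phi(S)\geq\alpha d(S)$ for $S\leq V$, the case of $V^*$ being the same. Minimize $\phi(S)-\alpha d(S)$, and take a minimizer with $d(S)$ maximal. If the minimum is negative then $0<d(S)<1$. For $g\in A$, both $gS$ and, by \eqref{e: submod}, $S+gS$ are minimizers. So $d(S+gS)=d(S)$. Hence $S$ is invariant, contrary to irreducibility.
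\end{proof}

\section{Linear actions}\label{s: actions}

In this section $B$ is an arbitrary coarse group.

\subsection{Affine spaces containing an orbit}

Let $B$ act $\F_p$-linearly on a space containing a point $y$. Say that a subspace $R$ \emph{captures} $X\subseteq B^k$ if $Xy$ lies in a coset of $R$.

\begin{lem}\label{l: container}
Let $\mathcal F$ be a family of subspaces closed under intersection and under the action. Let $R\in\mathcal F$ have least exponent among the members that capture a full subset of $B^k$, and let $X$ be a full subset captured by $R$. Then there are a full $X'\subseteq X$ and $g_0\in X'$ with $e(R\cap g_0g^{-1}R)=e(R)$ for all $g\in X'$.
\end{lem}

\begin{proof}
The sets $g^{-1}X$, for $g\in X$, are full in $B^{2k}$. By Cauchy--Schwarz there is $g_0\in X$ such that $g_0^{-1}X\cap g^{-1}X$ is full for a full set of $g\in X$. The full set $X\cap g_0g^{-1}X$ is captured by $R\cap g_0g^{-1}R$, so minimality applies.
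\end{proof}

\begin{cor}\label{c: corner}
Let $U$ be irreducible over $K$, and let $Z,I$ be $K$-subspaces with $d(Z)>0$. If $(b-b')Z\subseteq I$ for all $b,b'$ in a full subset of $B^k$, then $d(I)=d(U)$.
\end{cor}

\begin{proof}
We may assume that $d(I)$ is minimal. Apply Lemma~\ref{l: container} to the inclusion $y\in\Hom_K(Z,U)$ and the family of spaces $\Hom_K(Z,I)$. Then $g^{-1}I$ takes negligibly many values for $g\in X'$, so $I$ is invariant by Lemma~\ref{l: orbits}(2). If $d(I)=0$, the elements of $X$ have negligibly many restrictions to $Z$. Every subspace of $Z$ is then invariant, contrary to irreducibility.
\end{proof}

\subsection{Slopes}

\begin{lem}\label{l: amplify}
Let $a,b,s,t>0$ be real numbers with $2a<b$, and let $N$ be a fixed positive integer. Suppose a relation between sets $X$ and $Y$ has density of exponent at least $-a$. Attach a subspace $J_y$ to each $y\in Y$. Suppose that, for every sum $J$ of these subspaces with $d(J)<t$ (including $J=0$), the proportion of $y$ with $d(J+J_y)<d(J)+s$ has exponent at most $-b$.

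Then there are $y_1,\dots,y_N$ whose common neighbourhood in $X$ has exponent at least $e(X)-Na$, and such that
\[
d(J_{y_1}+\dots+J_{y_N})\geq\min\{t,(1-2a/b)Ns\}.
\]
\end{lem}

\begin{proof}
Choose the $y_i$ independently at random. By convexity, the expected density of their common neighbourhood has exponent at least $-Na$. Call step $i$ bad if the sum so far has $d<t$ and increases by less than $s$. The probability of more than $2aN/b$ bad steps has exponent at most $-2Na$. These outcomes may therefore be discarded.
\end{proof}

The next result shows that small orbits on random tuples always have a linear explanation.

\begin{prop}\label{p: slope}
Let $B$ act linearly on a $K$-module $U$ with $d(U)<\infty$, where $K$ is a fixed finite field of characteristic $p$ or $K=\Lambda$. For each submodule $Z$ there is a submodule $I$ such that $d(I)\leq\sigma_B(Z)$ and $(b-b')Z\subseteq I$ for all $b,b'$ in a full subset of $B$.
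\end{prop}

\begin{proof}
Put $u=d(U)$ and $\sigma=\sigma_B(Z)$. We may assume $\sigma<u$. It suffices to find an $\F_p$-subspace $I$, since we can pass to the largest submodule inside it. Let $0<\eta<u-\sigma$ and $0<\eps<\eta/100$. Choose $h<1$ so that $F(h)\geq(\sigma-\eps)h$ and $F(2h)\geq(2\sigma-\eps)h$. Note that $F(h)\leq\sigma h$. Put $m=hn$.

For $w\in Z^m$, let $\mu_w$ be the distribution of $bw$, with $b$ uniform in $B$. If $w$ is typical, then $\mu_w$ has support of exponent $F(h)$ and, by Lemma~\ref{l: orbits}(1), atoms of exponent at most $-F(h)$. The same applies to the joint distribution $P$ of $(bw,bw')$, with $F(2h)$ in place of $F(h)$. Write $\mathsf H$ for entropy to base $q$. Jensen's inequality with respect to $P$ gives
\[
\log\sum_{y,y'}\mu_w(y)\mu_{w'}(y')\mu_{w+w'}(y+y')\geq\mathsf H(P)-\mathsf H(\mu_w)-\mathsf H(\mu_{w'})-\mathsf H(\mu_{w+w'}).
\]
So for typical $(w,w')$ the sum has exponent at least $-(\sigma+\eps)h$.

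For $\xi\in\widehat U^m$ put $\rho(\xi)=\mathbb E_w\,1_{w\text{ typical}}\,|\widehat{\mu_w}(\xi)|^2$. Expand the sum above in characters and average over $w,w'$. By Cauchy--Schwarz, $\sum_\xi\rho(\xi)^{3/2}$ has exponent at least $(u-\sigma-\eps)h$. By Parseval, $\sum_\xi\rho(\xi)$ has exponent at most $(u-\sigma+\eps)h$. It follows that
\[
\Xi=\{\xi\mid\rho(\xi)\geq q^{-5\eps hn^2}\}\quad\text{satisfies}\quad e(\Xi)\geq(u-\sigma-\eps)h.
\]
Let $J_\xi\leq\widehat U$ be generated by the entries of $\xi$, and relate $(b,b')\in B\times B$ to $\xi$ if $J_\xi$ annihilates $(b-b')Z$. The proportion of pairs related to $\xi$ is $\mathbb E_w|\widehat{\mu_w}(\xi)|^2\geq\rho(\xi)$.

We apply Lemma~\ref{l: amplify} with $Y=\Xi$, $a=5\eps h$ and $t=u-\sigma-\eta$. Put $\tau=\eta/(2u+2)$. If $d(J)<t$, then at most $|U|^{\tau m}(|J|p^{\tau m})^m$ tuples $\xi$ enlarge $J$ by at most $\tau m$ dimensions over $\F_p$. This number has exponent at most $(u-\sigma-\eta/2)h$. So we may take $s=\tau h/f$, $b=\eta h/4$ and $N=\lceil2t/s\rceil$.

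We obtain $J$ with $d(J)\geq t$ that annihilates $(b-b')Z$ for a proportion of pairs of exponent $-O_\eta(\eps)$. Fix a suitable $b'$ and let $I$ be the annihilator of $J$. Now let $\eps\to0$, then $\eta\to0$, and diagonalize.
\end{proof}

\subsection{Elements with small centralizer}

\begin{prop}\label{p: regular}
Let $B$ act on an $\F_q$-space $U_0$ with $d(U_0)\leq1$, and let $0<\zeta<d(U_0)/2$. Suppose every invariant subspace $I$ has $d(I)\leq\zeta$ or $d(U_0/I)\leq\zeta$. Then some $b\in B^2$ has a centralizer in $\GL(U_0)$ of exponent at most $5\zeta^2$.
\end{prop}

\begin{proof}
Choose an invariant $Z_1$ with $d(Z_1)\leq\zeta$ and $d(Z_1)$ maximal. Then choose an invariant $Z_2\supseteq Z_1$ with $d(U_0/Z_2)\leq\zeta$ and $d(Z_2)$ minimal. The quotient $U=Z_2/Z_1$ is irreducible for the part of $B^2$ that stabilizes $Z_1$ and $Z_2$.

Fix an integer $D>3\zeta^{-2}$, and let $K$ be the extension of $\F_q$ of degree $D!$. Since $U\otimes K\cong U^{D!}$, every invariant subspace of $U\otimes K$ has $d$ equal to a multiple of $d(U)$. So there is a chain of boundedly many invariant $K$-subspaces with irreducible quotients. Let $B'$ be the part of $B^2$ that stabilizes $Z_1$, $Z_2$ and this chain.

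Let $U'$ be one of the quotients, let $\lambda\in K$ and let $\gamma>0$. We claim that the set $X$ of $b\in B'$ whose $\lambda$-eigenspace $Z_b\leq U'$ has $d(Z_b)\geq\gamma$ is not full. Suppose it is full. Choose $b$ uniformly in $X$, and then $w$ uniformly in $Z_b^{hn}$. Each pair $(b,w)$ has probability of exponent at most $-e(B')-\gamma h$.

There are at most $|U'|^{hn}$ tuples $w$. For each of them, the set of $b\in B'$ with $bw=\lambda w$ has exponent at most $e(B')-e(B'w)$. Hence typically $e(B'w)\leq(d(U')-\gamma)h$. This holds for all rational $h>0$, so $\sigma_{B'}(Z_b)\leq d(U')-\gamma$ for some $b\in X$. That contradicts Proposition~\ref{p: slope} and Corollary~\ref{c: corner}, and the claim follows.

By diagonalization there is $b\in B'$ all of whose eigenspaces on $U\otimes K$ have dimension $o(n)$. An eigenvalue outside $K$ has multiplicity at most $n/D$. So $U$ has at most $(1/D+o(1))n$ invariant factors as an $\F_q[b]$-module. For any $\F_q[b]$-module $P$, it follows that $\Hom_{\F_q[b]}(U,P)$ and $\Hom_{\F_q[b]}(P,U)$ have dimension at most $(1/D+o(1))n\dim P$. Summing over pairs of factors of the filtration $0\leq Z_1\leq Z_2\leq U_0$ shows that $\End_{\F_q[b]}(U_0)$ has exponent at most $4\zeta^2+3/D$.
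\end{proof}

\section{Affine spaces of matrices}\label{s: sums}

Let $M=\End(V)\times\End(V^*)$, so that $e(M)=2$. We regard $\GL(V)$ as a subset of $M$ through its action on $W$.

\begin{prop}\label{p: affine}
No affine $\F_p$-subspace of $M$ of exponent less than $2$ contains a full subset of $A^3$.
\end{prop}

\begin{proof}
Suppose otherwise, and let $r<2$ be the least exponent that occurs. We construct a subring of exponent $r$, and from it a geometric subgroup.

\emph{Step 1: an approximate subring.} Apply Lemma~\ref{l: container} to left multiplication on $M$, with $y=1$ and the family of all $\F_p$-subspaces. We obtain $R_0$, $X'$ and $g_0$. Put $A'=g_0^{-1}X'$ and $R=\F_p+g_0^{-1}R_0$. Then $A'\subseteq R$ is a full subset of $A^6$, $e(R)=r$, and $e(R\cap a^{-1}R)=r$ for all $a\in A'$.

Let $sA'\subseteq R$ be the $s$-fold sumset. We claim that $e(sA')\to r$ as $s\to\infty$. If the limit is $r'$, then $sA'$ has doubling of arbitrarily small exponent when $s$ is large. By (PFR) and diagonalization, an affine space of exponent at most $r'$ contains a full subset of $A'$. Multiplying by $g_0$ and using minimality gives $r'\geq r$.

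For $a\in sA'$, the map $R\to M/R$ given by $y\mapsto ay$ has negligible image. So the multiplication map $R\times R\to M/R$ vanishes on a full set of pairs. By (SR) there are subspaces $R_1,R_2\subseteq R\subseteq R_3$, all of exponent $r$, with $R_1R_2\subseteq R_3$.

\emph{Step 2: a subring.} Consider pairs $(X,Y)$ of $\F_p$-subspaces with $1\in X\cap Y$ and $XY\subseteq R_3$. One such pair is $(R_1+\F_p,R_2+\F_p)$. Choose a pair with $\dim X+\dim Y$ maximal and, subject to this, $\dim X$ maximal. Since $X,Y\subseteq R_3$, we have $e(X\cap Y)=r$.

If $u\in X\cap Y$ is a unit of $M$, then
\[
(X+Xu,\;Y\cap u^{-1}Y)\qquad\text{and}\qquad(X\cap Xu^{-1},\;Y+uY)
\]
are again such pairs. Their total dimensions have average $\dim X+\dim Y$, so both are maximal. The second choice then forces $Xu=X$. Thus the subring $R'=\{u\in M\mid Xu\subseteq X\}$, which lies in $X$, contains every unit in $X\cap Y$.

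Let $C$ be a complement in $X\cap Y$ to the span of these units. The polynomial $t\mapsto\det_{\F_p}(1+t)$ has degree at most $2fn$, and on $C$ it is non-zero only at $0$. By the Chevalley--Warning theorem, $\dim C\leq2fn$. Hence $R'\subseteq R_3$ has exponent $r$. In particular a full subset of $A'$ lies in one coset of $R'$.

\emph{Step 3: an intertwining map.} By Corollary~\ref{c: corner}, every $R'$-submodule of $V$ or $V^*$ has $d\in\{0,1\}$. So $V$ and $V^*$ have composition factors $U$ and $U'$ with $d(U)=d(U')=1$. Let $D$ and $D'$ be their endomorphism fields. Elements of $R'$ that annihilate $U\oplus U'$ have rank $o(n)$. If $U\not\cong U'$, the density theorem therefore gives
\[
2>r=\frac f{|D:\F_p|}+\frac f{|D':\F_p|}.
\]
So $U\cong U'$, or $|D|>q$, or $|D'|>q$.

In the first case lift an isomorphism $U\to U'$ to an $\F_p$-linear map $\omega:V\to V^*$. In the second, lift $q+1$ distinct elements of $D$ to $\F_p$-linear maps $V\to V$. Their differences have rank $(f-o(1))n$, so one of them, $\omega$, is not within rank $o(n)$ of a scalar. The third case is the same. In all cases we have a map $\omega:V_1\to V_2$ such that $[y,\omega]=y\omega-\omega y$ has rank $o(n)$ for all $y\in R'$. By Lemma~\ref{l: geometric}, its geometric subgroup $H$ has $e(H)<1$.

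Let $a\in A'$ and $t=[a,\omega]$. For $y$ in the space $R'\cap a^{-1}R'$, which has exponent $r$, the map $ty=[ay,\omega]-a[y,\omega]$ has rank $o(n)$. Hence $tR$ is negligible, and $tb$ is constant for $b$ in a full subset of $A'$. Corollary~\ref{c: corner}, with $Z=V_1$ and $I=\ker t$, shows that $t$ has rank $o(n)$.

Thus $a\omega a^{-1}$ takes negligibly many values as $a$ runs over $A'$. This gives $c_A(H)=0$, a contradiction.
\end{proof}

\section{Orbits on random tuples}\label{s: tuples}

For $w$ uniformly random in $W^{xn}$, the orbit $Gw$ typically has exponent $2x-x^2$. Our aim is to show that $Aw$ has the same exponent up to $o(x^2)$ as $x\to0$.

For a split subspace $S$, let $F_S(x)$ be the typical value of $\phi(S+S(w))$. Let $k(S)$ be the largest value of $d(T)$ over split $T\supseteq S$ with $\phi(T)=\phi(S)$.

\begin{lem}\label{l: derivative}
For each $x\geq0$ and typical $w\in W^{xn}$, the right derivative of $F_S$ satisfies $F_S'(x)\geq2-k(S+S(w))$. In particular,
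\begin{equation}\label{e: first order}
F_S(x)\geq\phi(S)+2x-\tfrac2\alpha\,x\,(d(S)+x).
\end{equation}
\end{lem}

\begin{proof}
Let $B$ be the part of $A^2$ that fixes $S+S(w)$ pointwise. For typical $w$ we have $\sigma_B(W)=F_S'(x)$. Take $I$ from Proposition~\ref{p: slope}, with $Z=U=W$. Let $I^\perp$ be its orthogonal complement under the natural invariant form on $W$. The restriction of $b^{-1}$ to $I^\perp$ is constant on a full subset of $B$. So adding $I^\perp$ to $S+S(w)$ does not increase $\phi$, and $k(S+S(w))\geq d(I^\perp)\geq2-F_S'(x)$.

Lemma~\ref{l: semistable} gives $k(S+S(w))\leq\frac2\alpha(d(S)+2x)$. Integrating gives \eqref{e: first order}.
\end{proof}

The next proposition says that fixing a short random tuple forces almost nothing else to be fixed. It fails for the symplectic group, which fixes a covector for each vector that it fixes.

\begin{prop}\label{p: closure}
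For every $\eps>0$ there is $\theta>0$ with the following property. If $0<x<\theta$, then for typical $w\in W^{xn}$ every split $T\supseteq S(w)$ with $\phi(T)\leq(2+\theta)x$ has $d(T)\leq(2+\eps)x$.
\end{prop}

\begin{proof}
Let $\kappa$ be the infimum of the numbers that can replace $2+\eps$ in the conclusion, for some $\theta>0$. It is finite by Lemma~\ref{l: semistable}. Suppose $\kappa=2+\gamma$ with $\gamma>0$. Below, $\eps$ is small, and implied constants depend only on $q,\alpha,\gamma$.

Choose $\theta_0$ that works for $\kappa+\eps$, and put $\theta=\min\{\eps,\theta_0/10\}$. Since $\kappa-\eps$ does not work, there are arbitrarily small $x$ with the following property. A set $\mathcal G\subseteq W^{xn}$ of positive limiting density consists of tuples $w$ that admit a split $T(w)\supseteq S(w)$ with
\[
\phi(T(w))\leq(2+\theta)x,\qquad d(T(w))\geq(\kappa-\eps)x.
\]
Fix such an $x$, much smaller than $\theta$, and discard the atypical members of $\mathcal G$. Then $d(T(w))\leq(\kappa+\eps)x$ and, by \eqref{e: first order}, $\phi(S(w))\geq(2-\theta)x$ for all $w\in\mathcal G$. By \eqref{e: submod},
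\begin{equation}\label{e: absorb}
\phi(S+T(w))\leq\phi(S)+2\theta x\qquad\text{whenever }w\in\mathcal G\text{ and }S\supseteq S(w).
\end{equation}

\emph{Step 1: $T$ is almost additive.} By Cauchy--Schwarz, a positive proportion of triples in $\mathcal G^3$ have $w_4=w_1+w_2-w_3\in\mathcal G$. Take such a triple that is typical, and write $T_i=T(w_i)$. By \eqref{e: absorb},
\[
\phi(T_1+T_2+T_3+T_4)\leq6x+8\theta x\leq(2+\theta_0)\cdot3x.
\]
The choice of $\theta_0$, applied to $(w_1,w_2,w_3)\in W^{3xn}$, gives $d(T_1+\dots+T_4)\leq3(\kappa+\eps)x$.

On the other hand, let $(S,i)$ be $(T_1,2)$ or $(T_1+T_2,3)$. By \eqref{e: first order} we have $\phi(S+T_i)\geq\phi(S)+(2-\theta)x$. So $\phi(S\cap T_i)\leq2\theta x$ by \eqref{e: submod}, and $d(S\cap T_i)=O(\eps x)$ by Lemma~\ref{l: semistable}. Hence $d(T_1+T_2+T_3)\geq3\kappa x-O(\eps x)$. Therefore $T_4$ lies in $T_1+T_2+T_3+E$ for some split $E$ with $d(E)=O(\eps x)$.

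\emph{Step 2: a linear space.} Put $l=(\kappa+2)xn$. For $w\in\mathcal G$, choose a tuple $Y(w)\in W^l$ that begins with $w$ and spans $T(w)$. For the triples of Step 1,
\[
Y(w_4)=Y(w_1)P_1+Y(w_2)P_2+Y(w_3)P_3+Y_E.
\]
Here the $P_i$ are $l\times l$ matrices over $\Lambda$, and $Y_E$ has entries in $E$. We may arrange that $Y(w_i)P_i$ begins with $\pm w_i$, so that it determines $w_i$.

The set of possible $(P_1,P_2,P_3,Y_E)$ has exponent $O(x^2+\eps x)=O(\eps x)$. Fix the most popular value. We then have an additive equation in four variables, each ranging over a set of exponent $2x$, whose solution set has exponent at least $6x-O(\eps x)$. By H\"older's inequality, the additive energy of $\{Y(w)\mid w\in\mathcal G\}$ has exponent at least $6x-O(\eps x)$.

The Balog--Szemer\'edi--Gowers theorem and (PFR) now give an $\F_p$-subspace $\mathcal W\leq W^l$ with $e(\mathcal W)\leq2x$, and a set $\mathcal G_0\subseteq\mathcal G$ with $e(\mathcal G_0)\geq2x-O(\eps x)$, such that $Y(\mathcal G_0)$ lies in a coset of $\mathcal W$.

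\emph{Step 3: passing to one orbit.} By averaging, some $w\in W^{xn}$ has $gw\in\mathcal G_0$ for a set of $g\in A$ of exponent at least $\alpha-O(\eps x)$. Replacing $w$ by one of these images, we obtain $w_0\in\mathcal G_0$ such that $\{g\in A^2\mid gw_0\in\mathcal G_0\}$ has exponent at least $\alpha-O(\eps x)$.

For $g$ in this set, \eqref{e: absorb} gives $\phi(gT(w_0)+T(gw_0))\leq(2+3\theta)x$. So $d(gT(w_0)+T(gw_0))\leq(\kappa+\eps)x$. Hence $Y(gw_0)=gY(w_0)P+Y_E$, with $P$ and $Y_E$ as in Step 2.

Fix the most popular $(P,Y_E)$, and put $Y=Y(w_0)P$ and $T=S(Y)$. Then $d(T)=\kappa x+O(\eps x)$. There is a set $X_0\subseteq A^2$, with $e(X_0)\geq\alpha-O(\eps x)$, such that $X_0Y$ lies in a coset of $\mathcal W$.

\emph{Step 4: amplification.} Relate $g\in A^3$ to $h\in A$ if $gh\in X_0$, and put $J_h=hT$. We apply Lemma~\ref{l: amplify} with $a=O(\eps x)$, $t=\alpha/8$ and $s=d(T)-\tau$, where $\tau=\gamma x/4$.

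Let $J$ be split with $d(J)<t$. If $d(J\cap hT)\geq\tau$, then $h$ maps a split $Q\leq T$ with $d(Q)=\tau$ into $J$. Count the choices of $Q$, of $h|_Q$, and then of $h$. By Lemma~\ref{l: semistable}, these $h$ form a set of exponent at most
\[
\tau d(T)+\tau d(J)+\alpha-\alpha\tau/2\leq\alpha-\alpha\tau/4.
\]
So we may take $b=\alpha\tau/4$. With $N=\lfloor t/((\kappa+1)x)\rfloor$, we obtain $h_1,\dots,h_N$ such that
\[
d(h_1T+\dots+h_NT)\geq(1-O(\eps))Ns\geq(2+\gamma/2)Nx,
\]
and a subset of $A^3$ of exponent at least $\alpha-O(\eps)$ on which the linear map
\[
M\to(W^l/\mathcal W)^N,\qquad g\mapsto(gh_iY+\mathcal W)_{i\leq N}
\]
is constant.

The image of this map has exponent at least $d(\sum_ih_iT)-Ne(\mathcal W)\geq\gamma Nx/2$. This is at least a positive constant independent of $\eps$. Letting $\eps\to0$ and diagonalizing, we contradict Proposition~\ref{p: affine}.
\end{proof}

\section{Proof of Theorem~\ref{t: limit}}\label{s: limit}

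Take $\theta$ from Proposition~\ref{p: closure} with $\eps=\frac1{10}$, and let $x>0$ be sufficiently small. For $0<y\leq x$, Lemma~\ref{l: derivative} and that proposition give $F_0'(y)\geq2-\frac{21}{10}y$. Hence
\begin{equation}\label{e: second order}
F_0(x)\geq2x-\tfrac{21}{20}x^2.
\end{equation}

\subsection{Elements of small rank}

For $w\in W^{xn}$ write $S=S(w)=E\oplus E'$, with $E\leq V$ and $E'\leq V^*$. With probability bounded away from $0$, the spaces $E$ and $E'$ have dimension $xn$ and pair non-degenerately. Fix a typical $w$ of this kind.

Then $V=E\oplus U_0$, where $U_0$ is the annihilator of $E'$. Put $L=\GL(E)$ and $L'=\GL(U_0)$, each acting trivially on the other summand. The group $L'$ is the pointwise stabilizer of $S$. So $B=A^2\cap L'$ is a coarse group of exponent $\alpha-F_0(x)$.

\begin{lem}\label{l: almost irreducible}
Every $B$-invariant subspace $Z\leq U_0$ satisfies $z\leq x/10$, where $z=\min\{d(Z),d(U_0/Z)\}$.
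\end{lem}

\begin{proof}
The stabilizer $H$ of $Z$ in $\GL(V)$ has $c_A(H)\leq2x$. By irreducibility of $V$ and diagonalization, $c_A$ is bounded away from $0$ on stabilizers of subspaces with $\alpha/4\leq d\leq1-\alpha/4$. As $x$ is small, $z<\alpha/4$.

Let $Z'$ be $Z$, or the annihilator of $E+Z$ in $V^*$, chosen so that $d(Z')=z$. It is $B$-invariant and meets $S$ trivially. Its pointwise stabilizer has index at most $|\GL(Z')|$ in its stabilizer. So $T=S+Z'$ satisfies
\[
d(T)=2x+z,\qquad\phi(T)\leq2x+z^2.
\]
Lemma~\ref{l: semistable} gives $\alpha z/2\leq2x+\alpha z/4$, that is, $z\leq8x/\alpha$. Thus $z^2\leq\theta x$, and Proposition~\ref{p: closure} gives $z\leq x/10$.
\end{proof}

By Proposition~\ref{p: regular} there is $b\in A^4\cap L'$ with $e(C_{L'}(b))\leq x^2/20$. The index of $LL'$ in $\GL(V)$ has exponent $2x-2x^2$, so $A^2\cap LL'$ has exponent at least $\alpha-2x+2x^2$. Conjugating $b$ by the elements of this set gives elements of $A^8\cap L'$, which has exponent $\alpha-F_0(x)$. Taking a large fibre, and using \eqref{e: second order},
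\[
e\bigl(A^4\cap(L\times C_{L'}(b))\bigr)\geq F_0(x)-2x+2x^2\geq\tfrac{19}{20}x^2.
\]
By Lemma~\ref{l: orbits}(1), it follows that $e(A^2\cap L)\geq\frac9{10}x^2$.

The elements $g\in L$ with $\operatorname{rank}(g-1)\leq xn/5$ form a set of exponent at most $\frac25x^2$. So $A^2\cap L$ contains an element $g$ with $xn/5\leq\operatorname{rank}(g-1)\leq xn$.

\subsection{Counting products}

The last conclusion holds for a positive proportion of all $w$. By the pigeonhole principle, a single value $m$ of the rank occurs for a proportion of $w$ of exponent $0$. Put $\rho=\lim m/n\in[x/5,x]$ and
\[
X=\{g\in A^2\mid\operatorname{rank}(g-1)=m\}.
\]
If $g\in X$ lies in $L$, then $E$ contains the image of $g-1$ and $E'$ contains the image of its transpose. For fixed $g$ and random $w$, this has probability of exponent at most $-2\rho(1-x)$. Therefore $e(X)\geq2\rho-2\rho x$.

Let $\mathcal P$ be the set of pairs $(u,v)$ of $n\times m$ and $m\times n$ matrices with $1+uv\in X$. Its density has exponent at least $-2\rho x$. Put $N=\lfloor1/\rho\rfloor$, so that the density of $\mathcal P^N$ has exponent at least $-2x$.

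The matrices $\mathbf u=(u_1,\dots,u_N)$ of rank at most $(N\rho-2\sqrt x)n$ have density of exponent at most $-4x$. So we can fix a matrix $\mathbf u$ of larger rank for which the set of $(v_1,\dots,v_N)$ with all $(u_i,v_i)\in\mathcal P$ has exponent at least $N\rho-2x$. With $g_i=1+u_iv_i$,
\[
g_1\cdots g_N=1+\sum_iu_iv_i',\qquad\text{where }v_i'=v_ig_{i+1}\cdots g_N.
\]
The map $(v_i)\mapsto(v_i')$ is injective, since the $v_i$ can be recovered in reverse order. The linear map $(v_i')\mapsto\sum u_iv_i'$ has kernel of exponent at most $2\sqrt x$. Hence
\[
\alpha=e(A^{2N})\geq N\rho-2x-2\sqrt x\geq1-3x-2\sqrt x.
\]
Letting $x\to0$ proves Theorem~\ref{t: limit}.\qed

\section{The main theorems}\label{s: deductions}

Intersecting with $G$ changes the index of a subgroup of $\GL(V)$ by a factor less than $q$, which has no effect on exponents.

\begin{proof}[Proof of Theorem~\ref{t: product}]
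Take a sequence of counterexamples $A$ with $n\to\infty$ and $\eps\to0$. Since (1) fails, Ruzsa's inequalities show that $\bar A$ is a coarse group. Since (2) fails, $e(\bar A)\leq1-\delta$. Since (3) fails, $c_{\bar A}(H)\geq\delta(1-e(H))$ for every geometric $H$ with $e(H)<1$. This contradicts Theorem~\ref{t: limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: flat}]
Take a sequence of counterexamples with $n\to\infty$ and $\eps\to0$. By (BG) there are a coarse group $A$ with $e(A)\leq1-\delta$ and an element $x$ with $\mu(xA)\geq|G|^{-o(1)}$. For geometric $H$ with $e(H)<1$ we have $\mu(xA)\leq|AH/H|\,|G:H|^{-\delta}$. So $c_A(H)>0$, again contradicting Theorem~\ref{t: limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: cover}]
We may assume $\delta<1$. Let $\eta$ be a small multiple of $\delta$. Every set containing $A$ meets at least $|G:H|^\delta$ left cosets of each geometric $H$. So boundedly many applications of Theorem~\ref{t: product}, with $\eta$ in place of $\delta$, give a bounded power of $\bar A$ of size at least $|G|^{1-\eta}$.

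The theorem of \cite{ekl} states that, for non-empty $X\subseteq G$, the set $XX^{-1}XX^{-1}$ contains a conjugate of a standard subgroup $\SL_{n-t}(q)$ of index at most $(|G|/|X|)^C$, where $C$ is absolute. Hence a bounded power of $\bar A$ contains a group $L=\SL(U)\times1_E$, where $V=U\oplus E$ and $t=\dim E\leq\delta n/8$.

A random $g\in A$ maps a given line to another given line with probability at most $q^{-\delta(n-1)}$, and likewise for hyperplanes. By the union bound, some $g\in A$ satisfies $E\cap gE=0$ and $U+gU=V$.

Let $U_0$ be a complement to $(E+gE)\cap U\cap gU$ in $U\cap gU$. Let $C\supseteq E+gE$ be a complement to $U_0$ in $V$, so that $\dim C\leq4t\leq\dim U_0$. Now $C=(C\cap U)+(C\cap gU)$, and every map $C\to U_0$ is the sum of one that kills $E$ and one that kills $gE$. Therefore both unipotent groups $1+\Hom(U_0,C)$ and $1+\Hom(C,U_0)$ lie in $L\cdot gLg^{-1}$. Also $\SL(U_0)\leq L$.

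Finally, take any element of $G$ and consider its restriction to $C$. Three left multiplications from the two unipotent groups make, in turn, its $U_0$-component injective, its $C$-component the identity, and its $U_0$-component zero. The resulting element lies in $(1+\Hom(U_0,C))\SL(U_0)$. So $G$ is a product of five of these subgroups.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t: expand}]
Put $m=\lceil\delta n\rceil$ and $\lambda=\max\{\lambda_\Omega(\mu),|G|^{-1}\}$. We may assume $\lambda<1$. Let $\ell$ be minimal with $\lambda^\ell\leq|G|^{-1}$, and note that $|G|^{-1/\ell}\leq\lambda^{1/2}$.

Each element of $G$ has equally many fixed points on $V$ and on $V^*$. So the permutation representations on $W^j$ and $V^{2j}$ are isomorphic. If $2j\leq m$, every orbit on $V^{2j}$ is a quotient of $\Omega$, so every constituent of $\mathbb C^{W^j}$ occurs in $\mathbb C^\Omega$. Therefore $\nu=\mu^{*\ell}$, and each of its convolution powers, satisfies
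\begin{equation}\label{e: equi}
\nu\{g\mid gw=w'\}\leq2/|Gw|\qquad(w,w'\in W^j,\ 2j\leq m).
\end{equation}

Put $\eta=\delta/20$. We claim that there is $\eps>0$ such that, for large $n$, every symmetric $\nu$ satisfying \eqref{e: equi} and $\|\nu\|^2\geq|G|^{\eta-1}$ has $\|\nu*\nu\|\leq|G|^{-\eps}\|\nu\|$. Otherwise (BG) gives a coarse group $A$ with $e(A)\leq1-\eta$ and $\nu(xA)\geq|G|^{-o(1)}$. By \eqref{e: equi}, $e(Aw)=e(Gw)$ for all the tuples $w$ concerned. Since $|Aw|\leq|AH/H|\,|Hw|$, Lemma~\ref{l: geometric} gives $c_A(H)>0$ for every geometric $H$ with $e(H)<1$. This contradicts Theorem~\ref{t: limit}, and proves the claim. Hence $\|\mu^{*k\ell}\|^2\leq|G|^{\eta-1}$ for some $k=k(q,\delta)$.

Let $\pi$ be a non-trivial irreducible representation. If it occurs in $\mathbb C^\Omega$, then $\|\pi(\mu)\|_{\rm op}\leq\lambda$. Suppose it does not, and put $j=\lfloor m/4\rfloor$. Then $\pi$ has no non-zero vector fixed by $\SL_{n-2j}(q)$, since this group is the stabilizer of a tuple in $W^{2j}$.

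In a non-trivial representation of $\SL_r(q)$, $r\geq3$, the transvections with a given axis have $q^{r-1}-1$ non-trivial weight spaces of equal positive dimension. One of these is a representation of $\SL_{r-2}(q)$. Applying this $j$ times gives $\dim\pi\geq q^{j(n-2j)}\geq|G|^{2\eta}$. By Plancherel's formula,
\[
\|\pi(\mu)\|_{\rm op}^{2k\ell}\leq\frac{|G|\,\|\mu^{*k\ell}\|^2}{\dim\pi}\leq|G|^{-\eta}.
\]
So $\|\pi(\mu)\|_{\rm op}\leq\lambda^{\eta/4k}$, as required.
\end{proof}

\section{Further work}

\subsection{Other fields and other groups}
Our constants depend on $q$, and the compactness argument does not make them explicit. Theorem~\ref{t: classical} treats the opposite regime, in which $n$ is fixed and $q$ varies. One would like Theorem~\ref{t: product} with $\eps$ depending only on $\delta$. We also expect analogues for the other classical groups, but have not proved them.

\subsection{Small sets}
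Theorem~\ref{t: product} says nothing about sets of size $|G|^{o(1)}$, which satisfy (3) automatically. In particular we have not proved Babai's conjecture for $\SL_n(q)$. Theorem~\ref{t: expand} reduces it, for fixed $q$, to a bound on the spectral gap of the action on $\delta n$-tuples. Can $\delta n$ be replaced by a constant?

\end{document}
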